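# Word maps and perfect groups of large weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** The weight of a group is the least number of elements that generate it as a normal subgroup. For every $n$ we construct a finitely generated perfect group of weight greater than $n$. The group is linear and has Kazhdan's property (T), and any $n$ of its elements die in one of its non-abelian finite simple quotients. The proof uses the homotopy fibre of the word map of a 2-complex, together with the conjugation action on that fibre. We also show that the largest weight of a perfect group on $d$ generators grows linearly with $d$, and that the fundamental groups of hyperbolic homology 3-spheres have unbounded weight.

## Introduction

The number of 2-cells that must be attached to a connected complex in order to make it simply connected is the *weight* $w(\Gamma)$ of its fundamental group $\Gamma$. The rank of the abelianization is a lower bound. For a perfect group this bound is vacuous, and a non-trivial finite perfect group does have weight one [14]. In 1976 Wiegold asked whether every finitely generated perfect group is the normal closure of one element [12, Problem 5.52]. Chen and Lodha [3] answered this in the negative in 2025, by showing that a free product of two non-trivial left-orderable groups has weight at least two. This leaves the problem of whether the weight of finitely generated perfect groups is bounded at all. To our knowledge, no such group was known to have weight three or more. Our main result, Theorem 1.7 below, shows that there is no bound.

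The argument can be stated in the language of Huebschmann's paper [10]. Let $K$ be the Kan group [11] of a complex $Y$ and let $G$ be a Lie group. Huebschmann replaces the representation space $\mathrm{Hom}(\pi_1Y,G)$ by the realization of the cosimplicial manifold $\mathrm{Hom}(K,G)$, a model for $\mathrm{Map}^o(Y,BG)$ on which $G$ acts by conjugation. When $Y$ is a 2-complex, the representation space is the fibre of the word map of the relators, and the model is its homotopy fibre. Points of the homotopy fibre are easy to produce. We show that a sufficiently large family of them, equivariant under a suitable finite group of conjugations, must contain a true representation. We then build a finitely generated perfect group around such a family.

Topological properties of word maps have been used to solve equations in groups since Gerstenhaber and Rothaus [7]. Closest to our argument are two later papers. Howie [9] used an equivariant degree to show that a free product of three non-trivial cyclic groups has weight greater than one. Klyachko and Thom [13] used the mod $p$ cohomology of $\mathrm{PU}(p)$ to solve equations in two variables. Howie's theorem, that of [3], and the recent proof of the Kervaire conjecture [16] all concern a single relator. Unbounded weight would follow from Gordon's conjecture on free products (see [9]), or from a conjecture of Osin and Thom on $\ell^2$-Betti numbers [17]. We use neither, and we prove neither. Our Euler class argument is the standard one for Borsuk–Ulam theorems [6], and cutting elementary matrices into pieces by a partition of unity is a familiar device in $K$-theory. The use of bundles to bound numbers of generators from below goes back to Swan [19]. What is new is the way these are combined.

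The groups are constructed in Section 1. In Section 2 we show that the weight can be a fixed fraction of the number of generators, which is optimal up to the constant. In Section 3 we prove property (T); in particular, large weight need not come from a splitting as a free product. Section 4 treats finite presentations, acyclic 2-complexes and homology 3-spheres.

We write $[x,y]=xyx^{-1}y^{-1}$. Cohomology has coefficients in $\mathbb F_3$, and $H_V^*$ denotes Borel equivariant cohomology.

## 1. The equivariant family

Fix $n\ge1$, and put $m=16n$ and $G=\mathrm{SL}_3(\mathbb C)$. Let $Y$ be the 2-complex of a presentation $\langle x_1,\dots,x_d;\,r_1,\dots,r_n\rangle$. The relators define a word map $r\colon G^d\to G^n$, and $\mathrm{Hom}(\pi_1Y,G)=r^{-1}(1)$. By [10, Sections 2 and 3], the realization of $\mathcal H=\mathrm{Hom}(KY,G)$ is the homotopy fibre

$$|\mathcal H|=\{(\rho,\phi):\ \rho\in G^d,\ \ \phi\colon[0,1]\to G^n,\ \ \phi(0)=1,\ \ \phi(1)=r(\rho)\}.\tag{1.1}$$

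The reader may take (1.1) as a definition. The group $\mathrm{PGL}_3(\mathbb C)$ acts on $|\mathcal H|$ by conjugation.

We index rows and columns by $\mathbb Z/3$, write $e_{ab}$ for the matrix units, and put $x_{ab}(c)=1+c\,e_{ab}$ for $a\ne b$. Let $\omega=e^{2\pi i/3}$ and

$$A=\sum_a\omega^ae_{aa},\qquad B=\sum_a e_{a+1,a}.$$

Since $AB=\omega BA$, these matrices generate a subgroup $V\cong(\mathbb Z/3)^2$ of $\mathrm{PGL}_3(\mathbb C)$. We write $v\cdot x$ for its conjugation action on matrices. This action has two properties that we need.

- We have $A\cdot e_{ab}=\omega^{a-b}e_{ab}$ and $B\cdot e_{ab}=e_{a+1,b+1}$. Thus $V$ permutes the matrix units up to powers of $\omega$.
- The eight matrices $A^kB^l$ with $(k,l)\ne(0,0)$ form a basis of eigenvectors for $\mathfrak g=\mathfrak{sl}_3(\mathbb C)$. Thus $\mathfrak g$ is the sum of the eight non-trivial characters of $V$.

Let $E=V*\dots*V$ be the join of $m+1$ copies of $V$. It is a finite $(m-1)$-connected complex on which $V$ acts freely.

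**Proposition 1.2.** *Let $z\mapsto(\rho_z,\phi_z)$ be a continuous $V$-map from $E$ to $|\mathcal H|$. Then $r(\rho_z)=1$ for some $z\in E$.*

*Proof.* The complex representation $\mathfrak g^n$ has real dimension $m$. The exponential map and excision identify its Thom class with a class in $H^m_V(G^n,G^n\smallsetminus1)$. Let $\theta\in H^m_V(G^n)$ be the image of that class. Then $\theta$ vanishes on $G^n\smallsetminus 1$, and its restriction to the point $1$ is the Euler class

$$\varepsilon=\Big(\prod_{\chi\ne1}c_1(\chi)\Big)^{n}\in H^m(BV).$$

The classes $c_1(\chi)$ are non-zero linear forms in the polynomial subring $\mathbb F_3[y_1,y_2]$ of $H^*(BV)$, so $\varepsilon\ne0$. Since $E$ is $(m-1)$-connected, the map $H^m(BV)\to H^m_V(E)$ is injective. Hence the constant map from $E$ to $1$ pulls $\theta$ back to a non-zero class.

The paths $\phi_z$ form a $V$-homotopy from this constant map to $z\mapsto r(\rho_z)$. The latter map therefore also pulls $\theta$ back to a non-zero class, so it cannot take all its values in $G^n\smallsetminus1$. ∎

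We next choose functions on $E$. The group $V$ acts on functions by $(v\cdot f)(z)=f(v^{-1}z)$. Write a point of $E$ as $z=\sum_{i=0}^m t_i[v_i]$, with $v_i\in V$, $t_i\geq 0$ and $\sum t_i=1$. Let $\tau_i(z)$ be $t_i$ if $v_i=1$, and $0$ otherwise. With $\delta=1/(2m+2)$, put

$$q_i=\min(\tau_i/\delta,\,1),\qquad p_i'=\max(\tau_i-\delta,\,0),\qquad p_i=p_i'\Big/\sum_{j,v}v\cdot p_j'.$$

The denominator is $V$-invariant. It is positive because at each point some $t_j$ is at least $2\delta$. These continuous functions satisfy

$$\sum_{i,v}v\cdot p_i=1,\qquad p_iq_i=p_i,\qquad q_i\,(v\cdot q_i)=0\quad(v\ne1).\tag{1.3}$$

Put $U_i=\{q_i\ne0\}$ and $P_i=\{p_i\ne0\}$. The nine translates of $U_i$ are disjoint, and $q_i=1$ on $P_i$.

Let $f\colon E\to\mathbb C$ be continuous, with $f\,(v\cdot f)=0$ for all $v\neq1$. For $a\ne b$ define

$$X_{ab}(f)=1+\sum_{v\in V}(v\cdot f)\,(v\cdot e_{ab}).\tag{1.4}$$

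At each point at most one summand is non-zero, so $X_{ab}(f)$ is a continuous $V$-map from $E$ to $G$. Such maps form a group under pointwise multiplication.

If $f$ vanishes off $U_i$, then $X_{ab}(f)$ equals $x_{ab}(f)$ on $U_i$ and equals $1$ off $VU_i$. By equivariance, identities among such maps can be checked on $U_i$. Hence, if $f$ and $f'$ vanish off the same $U_i$ and $a,b,c$ are distinct,

$$X_{ab}(f)X_{ab}(f')=X_{ab}(f+f'),\qquad [X_{ab}(f),X_{bc}(f')]=X_{ac}(ff').\tag{1.5}$$

Reindexing the sum in (1.4) gives

$$X_{ab}(f)=X_{a'b'}\big(\omega^k\,(v\cdot f)\big)\qquad\text{whenever }v\cdot e_{ab}=\omega^ke_{a'b'}.\tag{1.6}$$

Let $R$ be the ring of functions on $E$ generated by $\omega$ and all the $v\cdot p_i$ and $v\cdot q_i$. It is finitely generated and $V$-invariant. Define

$$\Gamma=\big\langle\,X_{ab}(q_iu)\ :\ a\ne b,\ \ 0\le i\le m,\ \ u\in R\,\big\rangle .$$

Evaluation at a point $z\in E$ is a homomorphism $\rho_z\colon\Gamma\to G$.

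**Theorem 1.7.** *The group $\Gamma$ is finitely generated, perfect and linear over $\mathbb C$. For any $\gamma_1,\dots,\gamma_n\in\Gamma$ there is a point $z\in E$ such that*

$$\rho_z(\gamma_1)=\dots=\rho_z(\gamma_n)=1,$$

*and the image of every $\rho_z$ contains a conjugate of $\mathrm{SL}_3(\mathbb Z)$. In particular, $w(\Gamma)>n$.*

The symmetry is essential here. The full elementary group $\mathrm E_3(R)$ is the normal closure of the constant matrix $x_{01}(1)$. We shall see in Section 3 that $\Gamma$ restricts to a full elementary group over each $P_i$. The Euler class prevents the local normal generators from being assembled into a few global ones.

**Lemma 1.8.** *The elements $X_{ab}(p_ju)$, with $u\in R$, generate $\Gamma$. The group $\Gamma$ is perfect, and it is generated by finitely many elements of the form (1.4).*

*Proof.* These elements lie in $\Gamma$ because $p_ju=q_j(p_ju)$. By (1.3) and (1.5),

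$$X_{ab}(q_iu)=\prod_{j,v}X_{ab}\big(q_iu\,(v\cdot p_j)\big).$$

Apply (1.6), with $v^{-1}$ in place of $v$, to the factor indexed by $(j,v)$. That factor becomes $X_{a'b'}(p_ju')$ with $u'=\omega^k\,v^{-1}\cdot(q_iu)\in R$. This proves the first assertion.

For distinct $a,b,c$ and $u,u'\in R$, (1.3) and (1.5) give

$$X_{ac}(p_juu')=[X_{ab}(p_ju),\,X_{bc}(q_ju')].$$

Taking $u'=1$ shows that $\Gamma$ is perfect. Now consider the finitely many elements $X_{ab}(p_j)$ and $X_{ab}(q_ju')$, where $u'$ runs over the given ring generators of $R$. By induction on the degree, the subgroup they generate contains $X_{ab}(p_ju)$ for every monomial $u$ and all $a\neq b$. By additivity it contains $X_{ab}(p_ju)$ for every $u\in R$. ∎

*Proof of Theorem 1.7.* By (1.4), $\Gamma$ is a subgroup of $\mathrm{SL}_3(R)$. The ring $R$ is Noetherian, reduced and torsion-free. It therefore embeds in the product of its quotients by the finitely many minimal primes. These quotients are finitely generated domains of characteristic zero, so each embeds in $\mathbb C$. Thus $\Gamma$ is linear.

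Let $z\in E$. By (1.3) there are $i$ and $v$ with $z\in vP_i$. Then $\rho_z(X_{ab}(q_i))=v\cdot x_{ab}(1)$ for all $a\ne b$. Hence the image of $\rho_z$ contains $v\cdot\mathrm{SL}_3(\mathbb Z)$.

By Lemma 1.8, $\Gamma$ has generators $X_{a_kb_k}(f_k)$, $1\le k\le d$. Write $\gamma_1,\dots,\gamma_n$ as words $r_1,\dots,r_n$ in these generators, and let $Y$ be the 2-complex with these $n$ relators. For $0\le t\le1$ put

$$\rho_z^t=\big(X_{a_kb_k}(tf_k)(z)\big)_{1\le k\le d}\in G^d,\qquad\phi_z(t)=r(\rho_z^t).$$

Since $\rho_z^0=(1,\dots,1)$, the assignment $z\mapsto(\rho_z^1,\phi_z)$ is a continuous $V$-map from $E$ to $|\mathcal H|$. Proposition 1.2 gives a point $z$ with

$$\big(\rho_z(\gamma_1),\dots,\rho_z(\gamma_n)\big)=r(\rho^1_z)=1.$$

The normal closure of $\gamma_1,\dots,\gamma_n$ lies in the kernel of $\rho_z$, which is a proper subgroup of $\Gamma$. ∎

**Corollary 1.9.** *Any $n$ elements of $\Gamma$ lie in the kernel of a homomorphism from $\Gamma$ onto a non-abelian finite simple group.*

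*Proof.* The group $\rho_z(\Gamma)$ is non-trivial, finitely generated and linear, so it is residually finite by Mal'cev's theorem. It therefore has a finite simple quotient, which is non-abelian because $\Gamma$ is perfect. ∎

The quotient necessarily depends on the chosen elements, since each non-trivial finite quotient of $\Gamma$ has weight one.

## 2. The number of generators

A perfect group on $d\ge2$ generators has weight at most $d-1$, since killing all but one of the generators leaves a perfect cyclic group. This estimate has the correct order of magnitude.

**Theorem 2.1.** *Let $W(d)$ be the largest weight of a perfect group generated by $d$ elements. For $d\geq 2$,*

$$\frac{d-12}{192}<W(d)\le d-1 .$$

For the proof, let $\Delta$ be the subgroup of $\Gamma$ generated by the elements $X_{ab}(p_i)$ and $X_{ab}(q_i)$. There are $12(m+1)=192n+12$ of them.

**Lemma 2.2.** *The group $\Delta$ is perfect.*

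*Proof.* We have $X_{ac}(p_j)=[X_{ab}(p_j),X_{bc}(q_j)]$, so it remains to treat a generator $T=X_{ab}(q_i)$. Collecting terms in (1.4), we can write

$$T=1+\sum_{s\in\mathbb Z/3}h_s\,e_{a+s,b+s},\qquad h_sh_{s'}=0\quad(s\ne s').$$

The functions $\bar p_j=\sum_v v\cdot p_j$ are $V$-invariant and have sum $1$. Hence $T=\prod_jT_j$, where $T_j=X_{ab}(q_i\bar p_j)$. The map $T_j$ is trivial off $VP_j$, and on $P_j$ it equals $\prod_s x_{a+s,b+s}(p_jh_s)$.

Fix $j$. Let $N$ consist of the elements of $[\Delta,\Delta]$ that are trivial off $VP_j$. This is a normal subgroup of $\Delta$. A $V$-map that is trivial off $VP_j$ is determined by its restriction to $P_j$. To prove that $T_j\in N$, it is therefore enough to find, for each $s$, an element of $N$ that restricts to $x_{a+s,b+s}(p_jh_s)$ on $P_j$.

The three pairs $(a+s,b+s)$ form an oriented triangle. Rename the indices $1,2,3$ so that

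$$T=x_{12}(h)\,x_{23}(h')\,x_{31}(h''),$$

where $h''$ is the chosen function $h_s$. At each point at most one of $h,h',h''$ is non-zero. Computing pointwise on $P_j$, we find

$$[T,X_{23}(p_j)]=x_{13}(p_jh)\,x_{21}(-p_jh''),$$

$$\big[[T,X_{23}(p_j)],\,X_{13}(q_j)\big]=x_{23}(-p_jh'').$$

The double commutator lies in $N$.

On $P_j$ the elements $X_{cd}(q_j)$ generate the group $\mathrm{SL}_3(\mathbb Z)$ of constant matrices. Conjugation by a suitable signed permutation matrix in this group, followed by inversion if necessary, turns $x_{23}(-p_jh'')$ into $x_{31}(p_jh'')$. This is the required element. Thus every $T_j$ lies in $[\Delta,\Delta]$, and so does $T$. ∎

*Proof of Theorem 2.1.* The proof of Theorem 1.7 shows that every $\rho_z$ is non-trivial on $\Delta$, and that any $n$ elements of $\Delta$ lie in the kernel of some $\rho_z$. Hence $W(192n+12)\ge n+1$ for $n\geq1$. For $d\ge204$, take $n=\lfloor(d-12)/192\rfloor$. For smaller $d$ the inequality $W(d)\ge1$ suffices. ∎

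We have not tried to optimize the constant, and we do not know whether $W(d)=d-1$.

## 3. Property (T)

For a ring $S$, let $\mathrm E_3(S)$ be the group generated by the matrices $x_{ab}(s)$, $s\in S$. We use the theorem of Ershov and Jaikin-Zapirain [5] that $\mathrm E_3(S)$ has property (T) for every finitely generated ring $S$ with unit. In a unitary representation $\pi$, a unit vector $\xi$ is called $(Q,\eta)$-invariant if $\|\pi(\gamma)\xi-\xi\|\le\eta$ for all $\gamma\in Q$.

**Theorem 3.1.** *The group $\Gamma$ of Theorem 1.7 has property (T).*

We need a lemma saying that relative property (T) depends only on the action on the normal subgroup. For abelian normal subgroups this idea is found in Cornulier and Tessera [4], and we claim no novelty for the general form.

**Lemma 3.2.** *Let $N$ be a normal subgroup of a discrete group $\Pi$. Suppose that the conjugation action on $N$ factors through a quotient $\Lambda$ of $\Pi$, and that $N\rtimes\Lambda$ has property (T). Then for every $\epsilon>0$ there are a finite set $Q\subset\Pi$ and $\eta>0$ such that every $(Q,\eta)$-invariant unit vector, in any unitary representation of $\Pi$, is $(N,\epsilon)$-invariant.*

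*Proof.* Let $\pi$ be a unitary representation of $\Pi$, and let $M$ be the von Neumann algebra generated by $\pi(N)$. Conjugation by $\pi(\gamma)$ defines an automorphism $\alpha_\gamma$ of $M$, which depends only on the image of $\gamma$ in $\Lambda$.

Represent $M$ in standard form. By [8, Lemma 2.10 and Theorem 3.2], each normal state $\varphi$ of $M$ is the vector state of a canonical unit vector $\xi_\varphi$, and

$$\|\xi_\varphi-\xi_\psi\|^2\le\|\varphi-\psi\|.$$

Moreover, there is a unitary representation $u$ of $\mathrm{Aut}(M)$ that implements the automorphisms and satisfies $u(\alpha)\xi_\varphi=\xi_{\varphi\circ\alpha^{-1}}$. The operators $\pi(x)\in M$, for $x\in N$, together with the $u(\alpha_\gamma)$, therefore give a unitary representation of $N\rtimes\Lambda$.

Let $\varphi$ be the state of $M$ defined by a unit vector $\xi$ of the original representation. For $x\in N$ and $\gamma\in\Pi$,

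$$\|\pi(x)\xi_\varphi-\xi_\varphi\|=\|\pi(x)\xi-\xi\|,\qquad\|u(\alpha_\gamma)\xi_\varphi-\xi_\varphi\|^2\le2\|\pi(\gamma)\xi-\xi\|.$$

Choose a finite generating set of $N\rtimes\Lambda$ contained in $N\cup\Lambda$. Let $Q$ consist of its members in $N$ and of lifts to $\Pi$ of its members in $\Lambda$. Suppose that $\xi$ is $(Q,\eta)$-invariant. If $\eta$ is small enough, independently of $\pi$, then property (T) places $\xi_\varphi$ within $\epsilon/2$ of an invariant vector [1, Section 1.1]. The first formula above now shows that $\xi$ is $(N,\epsilon)$-invariant. ∎

*Proof of Theorem 3.1.* Let $N_j$ be the normal closure in $\Gamma$ of all the elements $X_{ab}(p_ju)$, for fixed $j$. By Lemma 1.8,

$$\Gamma=N_0N_1\cdots N_m .$$

Fix $j$. Let $S$ be the ring of restrictions of elements of $R$ to $P_j$, and let $I=p_jS$. Each generator of $\Gamma$ is a product of elementary matrices over $R$, because

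$$X_{ab}(f)=\prod_v\big(1+(v\cdot f)(v\cdot e_{ab})\big).$$

Also, $X_{ab}(q_ju)$ restricts to $x_{ab}(u)$ on $P_j$. Thus restriction to $P_j$ maps $\Gamma$ onto $\mathrm E_3(S)$.

The elements of $N_j$ are trivial off $VP_j$, so restriction is injective on $N_j$. It identifies $N_j$ with the normal closure $\mathrm E_3(S,I)$ in $\mathrm E_3(S)$ of the matrices $x_{ab}(s)$ with $s\in I$. In particular, the action of $\Gamma$ on $N_j$ factors through $\mathrm E_3(S)$.

The ring

$$\widetilde S=\{(s,s')\in S\times S:\ s-s'\in I\}$$

is generated by the diagonal copy of $S$ and the element $(p_j,0)$, so it is finitely generated. The group $\mathrm E_3(\widetilde S)$ is generated by the diagonal copy of $\mathrm E_3(S)$ and the matrices $x_{ab}((s,0))$ with $s\in I$. Hence

$$\mathrm E_3(\widetilde S)\cong\mathrm E_3(S,I)\rtimes\mathrm E_3(S).$$

This group has property (T) by [5], so Lemma 3.2 applies to $N_j$.

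Take $\epsilon=1/(2m+2)$ for every $j$. We obtain a finite set $Q\subset\Gamma$ and $\eta>0$ such that every $(Q,\eta)$-invariant unit vector $\xi$ is $(\Gamma,\tfrac12)$-invariant. The vector of least norm in the closed convex hull of the orbit of $\xi$ is then non-zero and invariant. ∎

## 4. 2-complexes and 3-manifolds

Weight cannot increase on passing to a quotient. Any group that maps onto $\Gamma$ or $\Delta$ therefore has weight greater than $n$.

**Corollary 4.1.** *Every integer $n\ge1$ is the weight of a finitely presented perfect group with property (T).*

*Proof.* By a theorem of Shalom [18, Theorem 6.7], every discrete group with property (T) is a quotient of a finitely presented one. Choose such a group mapping onto $\Gamma$. Add finitely many relations, valid in $\Gamma$, which express its generators as products of commutators. The result is finitely presented and perfect, has property (T), and has some weight $w>n$. Killing $w-n$ members of a normal generating set of size $w$ leaves a group of weight exactly $n$. ∎

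**Corollary 4.2.** *There is an acyclic 2-complex with $192n+12$ cells in each of the dimensions one and two that cannot be made simply connected by attaching $n$ further 2-cells.*

*Proof.* By Lemma 2.2, each of the $d=192n+12$ generators $x_k$ of $\Delta$ is equal in $\Delta$ to a word $c_k$ in the commutator subgroup of the free group on $x_1,\dots,x_d$. The complex of the presentation

$$\langle x_1,\dots,x_d;\ x_1c_1^{-1},\dots,x_dc_d^{-1}\rangle$$

is acyclic, and its fundamental group maps onto $\Delta$. ∎

**Corollary 4.3.** *For every $n$ there is a closed hyperbolic integral homology 3-sphere whose fundamental group has weight greater than $n$.*

*Proof.* Thicken the complex of Corollary 4.2 to an orientable 4-dimensional handlebody $Z$ with handles of index at most two. Since $Z$ is acyclic, its boundary $M$ is an integral homology sphere. Since $Z$ is obtained from a collar on $M$ by adding handles of index at least two, $\pi_1M$ maps onto $\pi_1Z$.

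To pass to a hyperbolic manifold we follow Boileau and Wang [2]. Myers [15] showed that every loop in a closed orientable 3-manifold is homotopic to a knot with hyperbolic complement. Choose such a knot in $M$ that is null-homotopic, with meridian $\mu$ and preferred longitude $\lambda$. By Thurston's Dehn filling theorem, the manifold $M'$ obtained by filling along $\mu\lambda^k$ is hyperbolic for large $k$. It is again a homology sphere. Both $\mu$ and $\lambda$ are trivial in $\pi_1M$, so $\pi_1M'$ maps onto $\pi_1M$. ∎

The group of a link with $n$ components in $S^3$ is normally generated by $n$ meridians. Hence the manifolds of Corollary 4.3 cannot be obtained by Dehn surgery on such a link. We understand that homology spheres of arbitrarily large surgery number have also been obtained with instanton methods, by Daemi, Miller Eismeier and collaborators. The point of Corollary 4.3 is that the obstruction is already present in the fundamental group.
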